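\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\dg}{\dim_\Gamma}
\newcommand{\cC}{{\mathcal C}}

\title[Dissolving eigenvalues on covers]{Dissolving eigenvalues of periodic operators on Riemannian covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We fix an infinite Galois cover of a closed manifold, with arbitrary deck group, and prove that for a generic metric or potential on the base the lifted operator has no $L^2$ eigenvalues. We prove the same for the Landau Hamiltonian with a generic periodic potential and any flux, rational or not. For finite groups the argument shows that eigenspaces are generically irreducible, with no hypothesis relating the group to the dimension. The main tool is the second order term of a Grushin problem, the term behind the Fermi golden rule.
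\end{abstract}

\maketitle

\section{Introduction}

This note concerns the point spectrum of elliptic operators that are periodic under a discrete group. The basic example is the Laplacian on the universal cover of a closed manifold. When the group is infinite, an $L^2$ eigenvalue has infinite multiplicity, and it may be embedded in the continuous spectrum. Thomas \cite{Th} showed that periodic Schr\"odinger operators on Euclidean space have no eigenvalues; see Kuchment \cite{Ku} for a survey. Kobayashi, Ono and Sunada \cite{KOS} studied general Riemannian covers and found that eigenvalues do occur there. Donnelly and Garofalo \cite{DG} excluded eigenvalues under geometric conditions on the manifold. This leaves the question of whether a \emph{generic} periodic operator has none.

The answer is known when Floquet theory or a tree structure is available. Klopp \cite{Kl} treated the Landau Hamiltonian with rational flux. The recent preprint \cite{Ten} treats generic periodic principal coefficients on $\RR^n$. Faust and Kachkovskiy \cite{FK} treated $\ZZ^n$-periodic graphs, and Banks, Garza-Vargas and Mukherjee \cite{BGM} treated universal covering trees. For a finite group the corresponding question is whether eigenspaces are generically irreducible. Zelditch \cite{Ze}, extending work of Albert \cite{Al} and Uhlenbeck \cite{Uh}, proved this for finite covers whose dimension is at least the degree of every orthogonal irreducible representation of the group. To my knowledge the question was open for general infinite groups, for irrational flux, and for finite groups without the dimension hypothesis. We settle these three cases by one argument.

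The idea comes from Wang's Fermi golden rule for 0th order operators \cite{Wa}. There a Grushin problem reduces an embedded eigenvalue to an effective Hamiltonian $E_{-+}$. Its second derivative contains the term $\langle R\dot Pu,\dot Pu\rangle$, where $R$ is the reduced resolvent, and the imaginary part of this term moves the eigenvalue off the real axis. In our setting the resolvent has no known continuation. We instead remove from it a spectral window that exceeds the eigenspace by a small von Neumann dimension. The same term is then real. We show that for a rapidly oscillating perturbation it takes different values on different parts of the eigenspace, so that the eigenspace breaks up.

\subsection{Main results}
Let $(X,g)$ be a connected Riemannian manifold of dimension $n\geq2$. Let $\Gamma$ be a discrete group acting effectively and properly by isometries, with $X/\Gamma$ compact. The action need not be free. We write $\Delta_g\geq0$ for the Laplacian and $\cC$ for the Fr\'echet space of smooth real $\Gamma$-invariant functions. Eigenvalues always mean $L^2(X)$ eigenvalues. An eigenspace of $\Delta_g+V$, $V\in\cC$, is called \emph{reducible} if it has a nonzero proper closed subspace that is stable under $\Gamma$ and under complex conjugation.

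We call $\mathcal E\subset\cC$ \emph{thin} if the following holds for every linear subspace $\cC_0\subset\cC$ that is dense in the $C^2$ norm: there are closed sets $E_1,E_2,\dots\subset\cC$ covering $\mathcal E$, and $h_i\in\cC_0$, such that every line $f+\RR h_i$ meets $E_i$ in at most two points.

A thin set is meagre. It also has probability zero for every random series $f_0+\sum\xi_j\phi_j$ converging in $\cC$, provided that the $\phi_j$ span a $C^2$-dense subspace and the $\xi_j$ are independent and have densities. This follows from Fubini's theorem.

\begin{theo}\label{t1}
With $X$, $g$, $\Gamma$ as above, the following hold.
\begin{enumerate}
\item The set of $V\in\cC$ for which $\Delta_g+V$ has a reducible eigenspace is thin.
\item The set of $f\in\cC$ for which $\Delta_{e^{2f}g}$ has a reducible eigenspace is thin.
\item The metrics whose Laplacian has a reducible eigenspace form a meagre subset of the space of smooth $\Gamma$-invariant metrics.
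\end{enumerate}
If $\Gamma$ is infinite, then outside these sets the operators have no eigenvalues.
\end{theo}

In particular, for a generic metric on a closed manifold with infinite fundamental group, the Laplacian on the universal cover has purely continuous spectrum.

The second theorem concerns magnetic fields.

\begin{theo}\label{t2}
Suppose that $X$ is diffeomorphic to $\RR^2$. Let $A$ be a smooth real $1$-form such that $B=dA$ is $\Gamma$-invariant and not identically zero. Then the set of $V\in\cC$ for which $(-id-A)^*(-id-A)+V$ has an eigenvalue is thin.
\end{theo}

The last theorem applies to every analytic path of operators, generic or not.

\begin{theo}\label{t3}
Let $(g_t,V_t)$, for $t$ in an open interval $I$, be smooth $\Gamma$-invariant metrics and real potentials, real analytic in $t$ for the $C^2\times C^0$ norm. Then either $\Delta_{g_t}+V_t$ has an eigenvalue for every $t\in I$, or it has eigenvalues for at most countably many $t$. The same holds in the presence of a fixed magnetic potential as in Theorem \ref{t2}.
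\end{theo}

\noindent\textbf{Remark.}
We do not prove absolute continuity of the spectrum, which Klopp obtains for rational flux. The exceptional sets depend on the cover. Theorem \ref{t2} is proved only in dimension two.

\subsection{Examples}\

\noindent\textbf{Example 1} (Embedded eigenvalues). Let $X=\RR^2\times(\RR/2\pi\ZZ)$ with the metric $dx^2+dy^2+(d\theta-x\,dy)^2$. Let $\Gamma\simeq\ZZ^2$ be generated by
\[
(x,y,\theta)\mapsto(x+1,y,\theta+y),\qquad (x,y,\theta)\mapsto(x,y+2\pi,\theta).
\]
On functions $e^{ij\theta}u(x,y)$ the Laplacian acts as $D_x^2+(D_y+jx)^2+j^2$. The mode $j=0$ gives continuous spectrum $[0,\infty)$. The modes $j\neq0$ give the embedded eigenvalues $(2m+1)|j|+j^2$, $m\geq0$. So genericity is needed in Theorem \ref{t1}.

\medskip
\noindent\textbf{Example 2} (No splitting at first order). Let $X=\RR^2/2\pi\ZZ^2$, and let $\Gamma\simeq(\ZZ/3)^2$ act by translations. The eigenspace spanned by $e^{\pm ix_1}$, $e^{\pm ix_2}$ is reducible. Every invariant potential acts on it, to first order, as a multiple of the identity. For $k=2\cos3x_1$, the second order term $\langle Rkv,kv\rangle/\|v\|^2$ equals $\frac1{15}+\frac13$ for $v=e^{\pm ix_1}$ and $\frac19+\frac19$ for $v=e^{\pm ix_2}$. Proposition \ref{split} shows that such a discrepancy can always be found.

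\medskip
\noindent\textbf{Example 3} (Symmetric spaces). Let $(X,g)$ be a symmetric space of noncompact type, for instance hyperbolic space, and let $\Gamma$ be a cocompact lattice. Then $\Delta_g$ has no eigenvalues. By Theorem \ref{t3}, for \emph{every} $V\in\cC$ the operator $\Delta_g+tV$ has no eigenvalues, except for countably many $t$. The same holds for the Laplacians of $(1-t)g+tg_1$, $0\leq t\leq1$, for every invariant metric $g_1$.

\subsection{Organization of the paper}
Section \ref{pre} collects facts on von Neumann dimension and sets up the Grushin problem. Section \ref{sec:split} shows that the second order term splits every reducible eigenspace. Theorems \ref{t1} and \ref{t2} are proved in \S\ref{pf1}, and Theorem \ref{t3} in \S\ref{pf3}.

\section{Preliminaries}\label{pre}

We treat the magnetic and nonmagnetic cases together, putting $A=0$ in the latter. Let $U_\gamma u=e^{i\chi_\gamma}\,u\circ\gamma^{-1}$ be the unitary translations that commute with $-id-A$, with $U_e=I$. In the nonmagnetic case $\chi_\gamma=0$. In the magnetic case $\chi_\gamma$ exists because $X$ is simply connected, and $U$ is a projective representation.

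An operator or subspace is \emph{invariant} if it commutes with, or is preserved by, all $U_\gamma$. In the magnetic case we drop complex conjugation from the definition of reducibility.

\subsection{Von Neumann dimension}
The points with trivial stabilizer form an open set of full measure. Fix a measurable fundamental domain $F$. The formula $\tr T=\operatorname{Tr}(1_FT1_F)$ defines a faithful normal semifinite trace on the bounded invariant operators. For a closed invariant subspace $W$, let $\dg W$ be the trace of the orthogonal projection onto $W$. We use the following standard facts; see \cite{At}, \cite[Chapter 1]{Lu}, and \cite{BS} for the magnetic case.

\begin{enumerate}
\item[(a)] $\dg$ is additive over orthogonal sums and vanishes only on $\{0\}$. It is continuous along decreasing sequences of subspaces of finite $\Gamma$-dimension.
\item[(b)] For a bounded invariant $T:W_1\to W_2$,
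\[
\dg W_1=\dg\ker T+\dg\overline{\Ran T}.
\]
In particular, inside a space of finite $\Gamma$-dimension, the codimension of an intersection is at most the sum of the codimensions.
\item[(c)] Let $\Pi$ be the spectral projection of one of our operators onto a bounded set. Then $\tr\Pi<\infty$, and $D\Pi$ is bounded for every invariant differential operator $D$. A bounded invariant operator $S=\Pi S\Pi$ has a smooth kernel $K$, and
\[
\tr(DS)=\int_F(D_xK)(y,y)\,dy.
\]
\end{enumerate}

The next lemma is a form of the classical fact that an infinite discrete group has no square integrable irreducible representation.

\begin{lemm}\label{diffuse}
If $\Gamma$ is infinite, every nonzero eigenspace is reducible.
\end{lemm}

\begin{proof}
Suppose first that $W$ is a nonzero closed invariant subspace of an eigenspace, and that $W$ is irreducible over $\CC$. Let $P$ be the projection onto $W$ and $m=\dg W<\infty$. For $\psi,\psi'\in C_c(X)$, the operator
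\[
Q=\sum_\gamma\langle\,\cdot\,,U_\gamma\psi\rangle U_\gamma\psi'
\]
is bounded and invariant, and $\tr(QP)=\langle P\psi',\psi\rangle$. By Schur's lemma $PQP$ is a multiple of $P$. Hence, with $u=P\psi$ and $u'=P\psi'$,
\[
\sum_\gamma\langle v,U_\gamma u\rangle\langle U_\gamma u',v'\rangle=m^{-1}\langle u',u\rangle\langle v,v'\rangle,\qquad v,v'\in W.
\]
If $u_1,\dots,u_r\in PC_c(X)$ are orthonormal, it follows that the functions $\gamma\mapsto\sqrt m\,\langle u_j,U_\gamma u_j\rangle$ are orthonormal in $\ell^2(\Gamma)$. Each equals $\sqrt m$ at the identity, so Bessel's inequality gives $rm\leq1$. Thus $W$ is finite dimensional. This is impossible, because $U_\gamma u\to0$ weakly as $\gamma\to\infty$. The magnetic case follows.

In the nonmagnetic case, let $W\neq0$ be an eigenspace that is not reducible. Every real symmetric bounded invariant operator on $W$ is then scalar, by the spectral theorem. Applying this to $T^*T$ and $TT^*$, we see that the real bounded invariant operators $T$ on $W$ form a division algebra. By the Gelfand--Mazur theorem it has dimension at most four. So the complex commutant is finite dimensional, and $W$ contains a subspace that is irreducible over $\CC$. We have just excluded this.
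\end{proof}

\subsection{Grushin problems}\label{gru}
For the general theory see \cite{SZ}. Let $H$ be one of our self-adjoint operators minus a real number $\lambda$, and let $\mathcal D$ be its domain with the graph norm. Put $W=\ker H$, and let $P$ be the projection onto $W$. For $\eta>0$ put
\[
\Pi=1_{[-\eta,\eta]}(H),\qquad R=H^{-1}(I-\Pi),\qquad \epsilon_\eta=\tr(\Pi-P).
\]
By (a) and (c), $\epsilon_\eta\to0$ as $\eta\to0$.

Let $k:\mathcal D\to L^2$ be bounded and invariant, with $\|Rk\|_{\mathcal D\to\mathcal D}<1$. We consider the Grushin problem
\[
\begin{pmatrix}H+k&\iota\\ \Pi&0\end{pmatrix}:\mathcal D\times\Ran\Pi\to L^2\times\Ran\Pi,
\]
where $\iota$ is the inclusion. Its effective Hamiltonian, acting on $\Ran\Pi$, is
\[
E_{-+}(k)=-H-\Pi k(I+Rk)^{-1}.
\]
For $v\in W$ we put
\begin{equation}\label{beta}
\beta_v(k)=\langle k(I+Rk)^{-1}v,v\rangle=\langle kv,v\rangle-\langle kRkv,v\rangle+\cdots.
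\end{equation}

\begin{lemm}\label{grushin}
Under these assumptions the following hold.
\begin{enumerate}
\item $\dg\ker(H+k)=\dg\ker E_{-+}(k)\leq\dg W+\epsilon_\eta$.
\item If $H+k$ is invertible, then $E_{-+}(k)^{-1}=-\Pi(H+k)^{-1}\Pi$.
\item The space $Z(k)=W\cap\ker E_{-+}(k)$ satisfies
\[
\dg Z(k)\geq\dg\ker(H+k)-\epsilon_\eta,
\]
and $\beta_v(k)=0$ for all $v\in Z(k)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $w\in\Ran\Pi$, and consider the system
\[
(H+k)u+u_-=0,\qquad \Pi u=w,\qquad u_-\in\Ran\Pi.
\]
Applying $R$ and $\Pi$ to the first equation shows that the system is equivalent to
\[
u=(I+Rk)^{-1}w,\qquad u_-=E_{-+}(k)w.
\]
This gives (2). It also shows that $\Pi$ is an invariant isomorphism from $\ker(H+k)$ onto $\ker E_{-+}(k)$, which gives (1). For (3), apply (b) to the restriction of $\Pi-P$ to $\ker E_{-+}(k)$, and note that $\langle E_{-+}(k)v,v\rangle=-\beta_v(k)$ for $v\in W$.
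\end{proof}

Changing the metric also produces such a perturbation $k$. Indeed, after conjugation by the square root of the ratio of the volume forms, the operators of all invariant metrics act on the same $L^2$ space with the same domain. Part (1) therefore shows that the $\Gamma$-dimension of an eigenspace is upper semicontinuous as a function of the metric (in $C^2$), the potential (in $C^0$) and the e��igenvalue. We will use this in a Baire category argument in the spirit of Simon \cite{Si}.

\section{Splitting of eigenspaces}\label{sec:split}

We keep the notation of \S\ref{gru}. It is important that the subspaces in the next proposition do not depend on $\eta$.

\begin{prop}\label{split}
In the setting of Theorem \ref{t1} or Theorem \ref{t2}, suppose that $W$ is reducible. Then there are nonzero closed invariant subspaces $W_\pm\subset W$ with the following property. For every $\eta>0$ there exist $k\in\cC$ and $\delta>0$ such that
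\begin{equation}\label{gap}
\langle Rkv_+,kv_+\rangle-\langle Rkv_-,kv_-\rangle\geq\delta
\end{equation}
for all unit vectors $v_\pm\in W_\pm$.
\end{prop}

\begin{proof}
Choose a coordinate ball $O$ whose translates under $\Gamma$ are pairwise disjoint. In the magnetic case choose it so that $B$ does not vanish on $O$. Functions and differential operators supported in $O$ will be extended to invariant operators on $X$ without change of notation.

\medskip
\noindent\textbf{Step 1}. We expand the second order term for an oscillating potential. Fix a real $a\in C_c^\infty(O)$ and $\xi\in\RR^n\setminus0$, regarded as a $1$-form on $O$ with dual vector field $\xi^\sharp$. Lengths and inner products are taken in the metric $g$. Put
\[
k_N=2a\cos(N\xi\cdot x)\in\cC .
\]
On $O$ we have
\[
e^{-iN\xi\cdot x}He^{iN\xi\cdot x}=N^2|\xi|^2+NH_1+H,\qquad
H_1=2\langle\xi,-id-A\rangle-i\dv\xi^\sharp .
\]
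Define differential operators $D_j$ of order at most $j$ by
\begin{equation}\label{rec}
D_{-1}=0,\qquad D_0=|\xi|^{-2},\qquad D_j=-|\xi|^{-2}(H_1D_{j-1}+HD_{j-2}).
\end{equation}
Replacing $\xi$ by $-\xi$ multiplies $D_j$ by $(-1)^j$.

For a unit vector $v\in W$ and an integer $M$, let
\[
w=e^{iN\xi\cdot x}\sum_{j=0}^MN^{-2-j}D_j(av).
\]
By \eqref{rec} and (c), $Hw=e^{iN\xi\cdot x}av+O(N^{-M-1})$ in $L^2$, uniformly in $v$. By (c), all derivatives of unit vectors in $\Ran\Pi$ are bounded in $L^2$. Integration by parts therefore gives $\Pi w=O(N^{-\infty})$. Since $RH=I-\Pi$, we obtain
\[
R(e^{iN\xi\cdot x}av)=w+O(N^{-M-1}).
\]
We use this for $\xi$ and $-\xi$ and pair with $k_Nv$. The terms containing $e^{\pm2iN\xi\cdot x}$ are $O(N^{-\infty})$. As $M$ is arbitrary,
\begin{equation}\label{exp}
\langle Rk_Nv,k_Nv\rangle\sim2\sum_{j\text{ even}}N^{-2-j}\langle T_jv,v\rangle,\qquad T_j=PaD_jaP,
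\end{equation}
uniformly over unit vectors $v\in W$.

The constants in the remainders depend on $\eta$, but the operators $T_j$ do not. They are bounded and invariant. For even $j$ they are self-adjoint, because the left side of \eqref{exp} is real. In the next two steps we find $a$ and $\xi$ for which one of them is not scalar.

\medskip
\noindent\textbf{Step 2}. Let $P_1$ be the projection onto a subspace that makes $W$ reducible, and put
\[
S=P_1-\frac{\tr P_1}{\tr P}\,P .
\]
Then $S\neq0$ is self-adjoint and $\tr S=0$. Its kernel satisfies $H_xK=0$ and $K(x,y)=\overline{K(y,x)}$. In the nonmagnetic case $K$ is real. We study $K$ near the diagonal.

For $x,y\in O$, let $\varphi_y(x)$ be the integral of $A$ over the coordinate segment from $y$ to $x$. Write
\[
e^{-i\varphi_y(x)}K(x,y)=K_0(x,y)+iK_1(x,y)
\]
with $K_0$ and $K_1$ real. Since $\varphi_y(x)=-\varphi_x(y)$, the function $K_0$ is symmetric and $K_1$ is antisymmetric. In the nonmagnetic case $K_1=0$.

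For $q=0,1$, let $\ell_q\leq\infty$ be the minimum over $y\in O$ of the order of vanishing of $K_q(\cdot,y)$ at $y$. We claim that one of $\ell_0,\ell_1$ is finite. By Aronszajn's theorem \cite{Ar}, a solution of $Hu=0$ on the connected manifold $X$ that vanishes to infinite order at a point is zero. If $\ell_0=\ell_1=\infty$, then $K(\cdot,y)=0$ for all $y\in O$. Every $Sv$ then vanishes on $O$, hence everywhere, which contradicts $S\neq0$.

When $\ell_q$ is finite, we have, locally uniformly in $y$,
\[
K_q(y+\zeta,y)=Y_{q,y}(\zeta)+O(|\zeta|^{\ell_q+1}).
\]
Here $Y_{q,y}$ is a homogeneous polynomial of degree $\ell_q$, which is smooth in $y$ and nonzero for some $y$. Exchanging the two arguments of $K_q$ gives $Y_{q,y}(-\zeta)=(-1)^qY_{q,y}(\zeta)$. Thus $\ell_0$ is even and $\ell_1$ is odd, whenever they are finite.

Conjugation by $e^{i\varphi_y}$ replaces $A$ by
\[
A^y=A-d\varphi_y=\tfrac12B_y(x-y,\,\cdot\,)+O(|x-y|^2).
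\]
Let $H^0$ be the operator $H$ with $A$ replaced by $0$. The real part of the equation $H_xK=0$, in the new gauge, reads
\begin{equation}\label{real}
(H^0+|A^y|^2)K_0(\cdot,y)=\big(2\langle A^y,d\,\cdot\,\rangle+\dv A^y\big)K_1(\cdot,y).
\end{equation}
Both $A^y$ and $\dv A^y$ vanish at $y$. So the right side vanishes at $y$ to order at least $\ell_1$. In the magnetic case, if $\ell_1<\infty$, its term of degree $\ell_1$ is a nonzero multiple of $\partial_\vartheta Y_{1,y}$, where $\partial_\vartheta$ generates the rotations of the plane $(T_yX,g_y)$.

We deduce that
\begin{equation}\label{orders}
\ell_0<\infty,\qquad \ell_1\geq\ell_0-1.
\end{equation}
This is clear if $\ell_1=\infty$, and in particular in the nonmagnetic case. If $\ell_1$ is finite and \eqref{orders} fails, then $\ell_0\geq\ell_1+3$ by parity. The left side of \eqref{real} then has no term of degree $\ell_1$, so every $Y_{1,y}$ is rotation invariant. An odd polynomial in the plane with this property is zero, which contradicts the definition of $\ell_1$.

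From now on write $\ell=\ell_0$ and $Y_y=Y_{0,y}$. By \eqref{orders}, the right side of \eqref{real} has no term of degree $\ell-2$. Hence $Y_y$ is harmonic for the constant metric $g_y$.

\medskip
\noindent\textbf{Step 3}. We compute $\tr(T_\ell S)$. Let $D_\ell^y$ and $D_\ell^0$ be given by \eqref{rec} with $A$ replaced by $A^y$ and by $0$, respectively. By (c) and gauge covariance,
\[
\tr(T_\ell S)=\int_Oa(y)\,\Big[D^y_\ell\big(a\,(K_0+iK_1)(\cdot,y)\big)\Big](y)\,dy .
\]
The operator $D_\ell^y$ is a polynomial of degree at most $\ell$ in the components of $-id-A^y$, with coefficients independent of $A^y$. Since $A^y(y)=0$, the difference $D_\ell^y-D_\ell^0$, evaluated at $y$, involves only derivatives of order at most $\ell-2$. By \eqref{orders} we may therefore replace $D_\ell^y$ by $D_\ell^0$.

The operator $D_\ell^0$ has real coefficients, because $\ell$ is even. So only $K_0$ contributes to the real part of the trace. As $K_0(\cdot,y)$ vanishes to order $\ell$ at $y$, only the principal symbol $p_\ell(y,\sigma)$ of $D_\ell^0$ matters. By \eqref{rec},
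\[
p_\ell(y,\sigma)\equiv\big(-2\langle\xi,\sigma\rangle\big)^\ell\,|\xi|^{-2\ell-2}\pmod{|\sigma|^2}.
\]
The multiples of $|\sigma|^2$ annihilate the harmonic polynomial $Y_y$. Also $(\xi^\sharp\cdot\partial)^\ell Y_y=\ell!\,Y_y(\xi^\sharp)$. Hence
\begin{equation}\label{trace}
\operatorname{Re}\tr(T_\ell S)=(-4)^{\ell/2}\,\ell!\int_Oa(y)^2\,\frac{Y_y(\xi^\sharp)}{|\xi|^{2\ell+2}}\,dy .
\end{equation}
Choose $y_0$ and $\xi$ with $Y_{y_0}(\xi^\sharp)\neq0$, and take $a\neq0$ supported close to $y_0$. Then \eqref{trace} is nonzero. Since $\tr S=0$, the operator $T_\ell$ is not scalar on $W$.

\medskip
\noindent\textbf{Step 4}. For these $a$ and $\xi$, let $j$ be the first even index for which $T_j$ is not scalar. Choose $\alpha_-<\alpha_+$ such that the spectral subspaces
\[
W_-=1_{(-\infty,\alpha_-]}(T_j)W,\qquad W_+=1_{[\alpha_+,\infty)}(T_j)W
\]
are both nonzero. They are invariant and do not depend on $\eta$. By \eqref{exp}, the left side of \eqref{gap} with $k=k_N$ is at least
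\[
2(\alpha_+-\alpha_-)N^{-2-j}-C_\eta N^{-3-j}.
\]
This is positive for large $N$.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{pf1}

By Lemma \ref{diffuse}, it suffices in all cases to study the parameters for which some eigenspace is reducible.

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
For $f\in\cC$, let $L(f)$ be the operator with potential $f$, magnetic or not. In case (2) of Theorem \ref{t1}, let $L(f)=\Delta_{e^{2f}g}$. Put
\[
m(f,\mu)=\dg\ker(L(f)-\mu).
\]
This function is upper semicontinuous, by \S\ref{gru}. Fix a $C^2$-dense subspace $\cC_0\subset\cC$.

\medskip
\noindent\textbf{Part 1}. Suppose that $W=\ker(L(f_0)-\lambda)$ is reducible. Absorbing $f_0$ into the potential or the metric, we may take $f_0=0$. Let $H=L(0)-\lambda$. Then $m(f,\mu)=\dg\ker(H+k(f,\mu))$, where
\[
k(f,\mu)=f-\mu+\lambda
\]
for potentials, and
\[
k(f,\mu)=-e^{-cf}\Delta_g(e^{cf})-\mu e^{2f}+\lambda,\qquad c=\tfrac{n-2}2,
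\]
for conformal metrics. In the second case we have used the identity
\[
\Delta_{e^{2f}g}-\mu=e^{-(c+2)f}\big(H+k(f,\mu)\big)e^{cf}.
\]

In both cases $k$ is a smooth map from $C^2\times\RR$ to the bounded real invariant functions. At $(0,\lambda)$ we have $k=0$ and $\partial_\mu k=-1$. Let $h'$ denote the derivative of $k$ at this point in the direction $h\in\cC$. Thus
\[
h'=h\qquad\text{or}\qquad h'=-(c\Delta_g+2\lambda)h .
\]
In the conformal case $\lambda>0$, since $L^2$ harmonic functions are constant and $W$ is reducible. So in both cases $h\mapsto h'$ is a bijection of $\cC$. For $c>0$ this is the invertibility of a positive elliptic operator on the compact orbifold $X/\Gamma$. Consequently every element of $\cC$ is a uniform limit of functions $h'$ with $h\in\cC_0$.

Fix $\eta>0$ for the moment. For unit vectors $v\in W$, the functions $\beta_v(k(f,\mu))$ are real and smooth near $(0,\lambda)$, with bounds independent of $v$. At $(0,\lambda)$ they vanish and their $\mu$-derivative is $-1$. By the implicit function theorem, in a neighborhood independent of $v$,
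\begin{equation}\label{ift}
\beta_v(k(f,\mu))=0\iff\mu=\mu_v(f).
\end{equation}
The derivatives of $\mu_v$ up to order three are bounded uniformly in $v$. Differentiating \eqref{beta} and using $Rv=0$, we find at $f=0$
\begin{equation}\label{fgr}
\partial_h\mu_v=\langle h'v,v\rangle,\qquad
\partial_h^2\mu_v=\langle h''v,v\rangle-2\langle Rh'v,h'v\rangle,
\end{equation}
where $h''=\partial_h^2k+2(\partial_h\mu_v)\,\partial_h\partial_\mu k\in\cC$. The second formula is the counterpart of the golden rule in \cite{Wa}.

\medskip
\noindent\textbf{Part 2}. We claim that there are nonzero closed invariant subspaces $W_\pm\subset W$, numbers $\eta,\delta>0$, a direction $h\in\cC_0$ and an index $j\in\{1,2\}$ such that
\begin{equation}\label{small}
\epsilon_\eta\leq\epsilon:=\tfrac17\min(\dg W_+,\dg W_-)
\end{equation}
and, for all unit vectors $v_\pm\in W_\pm$,
\begin{equation}\label{sep}
\big|\partial_h^j(\mu_{v_+}-\mu_{v_-})(0)\big|\geq\delta .
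\end{equation}

Suppose first that $Pk_0P$ is not scalar on $W$ for some $k_0\in\cC$. Take for $W_\pm$ two spectral subspaces of $Pk_0P$, as in Step 4 above, and choose $\eta$ to satisfy \eqref{small}. If $h'$ is uniformly close to $k_0$, then \eqref{sep} holds with $j=1$.

Suppose instead that $Pk_0P$ is scalar for every $k_0\in\cC$. Then in \eqref{fgr} neither $\partial_h\mu_v$ nor $\langle h''v,v\rangle$ depends on $v$. Take $W_\pm$ from Proposition \ref{split}, then choose $\eta$ to satisfy \eqref{small}, and then take $k$ as in \eqref{gap}. If $h'$ is uniformly close to $k$, then \eqref{sep} holds with $j=2$. This proves the claim.

Choose $r>0$ so small that Lemma \ref{grushin} and \eqref{ift} apply for $\|f\|_{C^2}\leq r$ and $|\mu-\lambda|\leq r$. By the uniform bounds on $\mu_v$, we may also assume that $\partial_h^j(\mu_{v_+}-\mu_{v_-})$ has no zero in the ball $\|f\|_{C^2}\leq r$, for any unit vectors $v_\pm\in W_\pm$. The set
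\[
E=\big\{f\in\cC:\ \|f\|_{C^2}\leq r,\ \ m(f,\mu)\geq\dg W-\epsilon\text{ for some }\mu\in[\lambda-r,\lambda+r]\big\}
\]
is closed, by upper semicontinuity.

We show that every line in the direction $h$ meets $E$ in at most two points. Suppose that $f_1,f_2,f_3\in E$ are distinct and lie on such a line, with corresponding values $\mu_1,\mu_2,\mu_3$. By Lemma \ref{grushin} and \eqref{small}, each space $Z(k(f_i,\mu_i))$ has codimension at most $2\epsilon$ in $W$. Their intersection has codimension at most $6\epsilon<\dg W_\pm$. It therefore contains unit vectors $v_+\in W_+$ and $v_-\in W_-$. By \eqref{ift},
\[
\mu_{v_+}(f_i)=\mu_i=\mu_{v_-}(f_i),\qquad i=1,2,3.
\]
By Rolle's theorem, $\partial_h^j(\mu_{v_+}-\mu_{v_-})$ has a zero on the segment containing the $f_i$. This contradicts the choice of $r$.

\medskip
\noindent\textbf{Part 3}. Let $\mathcal T\subset\cC\times\RR^2$ be the set of triples $(f,\mu,m(f,\mu))$ for which $\ker(L(f)-\mu)$ is reducible. Part 2 attaches to each $(f_0,\lambda,m_0)\in\mathcal T$ a closed set $E$. This set contains the first component of every element of $\mathcal T$ in the neighborhood
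\[
\{\|f-f_0\|_{C^2}<r,\ |\mu-\lambda|<r,\ m>m_0-\epsilon\}.
\]
Since $\mathcal T$ is second countable, countably many of these neighborhoods cover it. The exceptional set of parameters is therefore thin. This proves (1) and (2) of Theorem \ref{t1}, as well as Theorem \ref{t2}.

It remains to prove (3). By (2), the metrics with no reducible eigenspace are dense. So it is enough to write the exceptional set as a countable union of closed sets.

If $\Gamma$ is infinite, we use for $N\geq1$ the set of metrics with an eigenvalue $\mu\leq N$ whose eigenspace has $\Gamma$-dimension at least $1/N$. It is closed by upper semicontinuity.

If $\Gamma$ is finite, then $X$ is compact. We use the set of metrics with an eigenvalue $\mu\leq N$ whose eigenspace contains two nonzero orthogonal real invariant subspaces. Along a convergent sequence of such metrics, these subspaces have bounded dimension. By elliptic regularity, a subsequence converges to a pair of the same kind for the limiting metric. So this set is closed as well.
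\end{proof}

\section{Proof of Theorem \ref{t3}}\label{pf3}

In \cite{Wa} the branches of an eigenvalue come from Weierstrass preparation applied to $\det E_{-+}$. Here $E_{-+}$ acts on an infinite dimensional space, so we use its Fuglede--Kadison determinant together with a theorem of Siu \cite{Siu}. It states that if $\psi\not\equiv-\infty$ is plurisubharmonic on a domain in $\CC^2$, with Lelong numbers
\[
\nu(p)=\liminf_{z\to p}\frac{\psi(z)}{\log|z-p|},
\]
then $\{\nu\geq c\}$ is a complex analytic subset for every $c>0$. We recall also that $\nu(p)=0$ whenever $\psi(p)>-\infty$.

\begin{proof}[Proof of Theorem \ref{t3}]
As in \S\ref{gru}, we conjugate the operators to a real analytic family $L_t:\mathcal D\to L^2$ of invariant self-adjoint operators on a fixed space. For $c>0$, the set
\[
\mathcal Z_c=\{(t,\mu)\in I\times\RR:\ \dg\ker(L_t-\mu)\geq c\}
\]
is closed in $I\times\RR$. So is the set $\mathcal Z_c'$ of its non-isolated points. If uncountably many $L_t$ have eigenvalues, then some $\mathcal Z_c$ is uncountable, and hence $\mathcal Z_c'\neq\emptyset$. We show that $\mathcal Z_c'$ then has a point over every $t\in I$.

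\medskip
\noindent\textbf{Step 1}. Fix $(t_0,\lambda)\in\mathcal Z_c'$. Apply \S\ref{gru} with $H=L_{t_0}-\lambda$ and with $\eta$ so small that $\epsilon_\eta<c$. For $z=(t,\mu)$ in a small complex bidisc about $(t_0,\lambda)$, put
\[
k(z)=L_t-L_{t_0}-\mu+\lambda,\qquad T(z)=E_{-+}(k(z)),\qquad \psi(z)=\tr\log|T(z)|,
\]
where the trace is taken on $\Ran\Pi$.

The function $T$ is holomorphic, and $\psi$ is plurisubharmonic, as observed by Brown \cite{Br}. Indeed, $2\psi$ is the decreasing limit as $s\downarrow0$ of $\tr\log(T^*T+s)$. Along any complex line,
\[
\partial\bar\partial\tr\log(T^*T+s)=s\tr\big((T^*T+s)^{-1}T'^*(TT^*+s)^{-1}T'\big)\geq0 .
\]
For real $t$ and nonreal $\mu$, Lemma \ref{grushin} and self-adjointness give
\begin{equation}\label{low}
|T(t,\mu)|\geq|\operatorname{Im}\mu| .
\end{equation}
So $\psi$ is finite at such points, and $\nu=0$ there.

\medskip
\noindent\textbf{Step 2}. Let $p=(t,\mu)$ be a real point of the bidisc, and put
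\[
m=\dg\ker T(p)=\dg\ker(L_t-\mu).
\]
We show that $\nu(p)=m$.

On $\ker T(p)$, the operator $T(z)$ has norm at most $C|z-p|$. By (b), the spectral subspace of $|T(z)|$ for $[0,C|z-p|]$ has $\Gamma$-dimension at least $m$. Hence $\psi(z)\leq m\log|z-p|+C'$, and so $\nu(p)\geq m$.

Conversely, let $\epsilon>0$. Choose $\sigma\in(0,1)$ such that the spectral subspace of $|T(p)|$ for $[0,2\sigma]$ has $\Gamma$-dimension at most $m+\epsilon$. By (b), for small $y>0$ the same bound holds for the spectral subspace of $|T(t,\mu+iy)|$ for $[0,\sigma]$. Together with \eqref{low}, this gives
\[
\psi(t,\mu+iy)\geq(m+\epsilon)\log y+(\tr\Pi)\log\sigma .
\]
Hence $\nu(p)\leq m+\epsilon$, and the assertion follows.

\medskip
\noindent\textbf{Step 3}. By Siu's theorem, $\Sigma=\{\nu\geq c\}$ is an analytic subset of the bidisc. By Steps 1 and 2, its points with real $t$ are exactly the points of $\mathcal Z_c$ in the bidisc.

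Since $(t_0,\lambda)$ is not isolated in $\Sigma$, there is a complex curve in $\Sigma$ through this point. The curve has no component in a line $\{t=\text{const}\}$ with $t$ real. By Weierstrass preparation, it therefore has points $(t,\mu)$ over every $t$ near $t_0$, with $\mu\to\lambda$ as $t\to t_0$. For real $t$ these points lie in $\mathcal Z_c$. They lie in $\mathcal Z_c'$, by continuity of the roots.

Since $\epsilon_\eta<c$, Lemma \ref{grushin} provides at each of these points a unit vector $v\in\ker H$ with $\beta_v(k(t,\mu))=0$. By \eqref{beta},
\[
\mu-\lambda=(t-t_0)\langle\dot L_{t_0}v,v\rangle+O(|t-t_0|^2+|\mu-\lambda|^2).
\]
Let $J\subset I$ be a compact interval. For $t_0\in J$ we have $|\langle\dot L_{t_0}v,v\rangle|\leq C(1+|\lambda|)$, with $C$ depending only on $J$. Thus there is a constant $C_J$ with the following property. For every $(t_0,\lambda)\in\mathcal Z_c'$ with $t_0\in J$, and every real $t$ close enough to $t_0$, there is a point $(t,\mu)\in\mathcal Z_c'$ with
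\[
|\arsinh\mu-\arsinh\lambda|\leq C_J|t-t_0| .
\]

Finally, fix $(t_*,\lambda_*)\in\mathcal Z_c'$ and $J=[t_*,t^*]\subset I$. Consider the set of $t\in J$ over which $\mathcal Z_c'$ has a point with
\[
|\arsinh\mu-\arsinh\lambda_*|\leq C_J(t-t_*).
\]
This set is closed and contains $t_*$. With each of its points it contains a right neighborhood in $J$. Hence it equals $J$. The same argument applies to the left of $t_*$. Thus $L_t$ has an eigenvalue for every $t\in I$.
\end{proof}

\end{document}
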